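\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Leb}{\mathcal L}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\partial}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Analytic dimension 1 and pinched curvature]{PI spaces of analytic dimension $1$ at infinity of optimally pinched manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

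\begin{abstract}
For all $n\ge3$ and $Q>n$ we construct a Hadamard manifold of dimension $n+1$ whose boundary is an Ahlfors $Q$-regular PI space of analytic dimension $1$. Its sectional curvature can be confined to $[-\kappa^2,-1]$ as soon as $Q<1+(n-1)\kappa$. Among manifolds whose curvature tensor has bounded derivative, this strict inequality is also necessary for the boundary to be $Q$-Loewner.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A PI space is a complete doubling metric measure space that supports a Poincar\'e inequality \cite{HK}. It has a measurable cotangent bundle \cite{Ch}, whose rank is its \emph{analytic dimension}. Several of the basic examples are boundaries of negatively curved spaces:
\begin{enumerate}
\item Carnot groups are punctured boundaries of homogeneous manifolds of negative curvature \cite{He}. Apart from $\R$, they have analytic dimension at least $2$.
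\item Boundaries of right-angled Fuchsian buildings \cite{BP1} have analytic dimension $1$, but also topological dimension $1$.
\end{enumerate}

Kleiner and Schioppa \cite[Theorem 1.1]{KS} showed that analytic dimension $1$ is compatible with any topological dimension $n$. Their spaces are self-similar and Ahlfors regular. They are branched quotients of the partial snowflake $(\R^n,d_\al)$, for some small $\al$. We write $\R^n=\R\times\R^{n-1}$ and use the following bilipschitz equivalent form of that metric:
\[
d_\al((x,y),(x',y'))=\max(|x-x'|,|y-y'|^\al).
\]

We show here that the same phenomenon occurs at infinity of smooth Riemannian manifolds, even when the curvature is arbitrarily close to $-1$, and we find the optimal pinching. A Hadamard manifold is complete, simply connected and nonpositively curved. We write $K$ for its sectional curvature and $\Rm$ for its curvature tensor.

\begin{theorem}\label{thm_main}
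Let $n\ge3$, $\al\in(0,1)$ and $\eps>0$ be arbitrary, and put $Q=1+(n-1)\al^{-1}$. There is a complete self-similar metric $d$ on $\R^n$ such that $X=(\R^n,d,\Leb^n)$ has the following properties.
\begin{enumerate}
\item There are a Hadamard manifold $Y^{n+1}$ with
\[
-\al^{-2}-\eps\le K\le-1,\qquad \sup|\nabla\Rm|<\infty,
\]
and a point $\omega\in\D Y$, such that $X$ is $\D Y\setminus\{\omega\}$ with a visual metric based at $\omega$ (Section \ref{sec_metric}).
\item $X$ is Ahlfors $Q$-regular. Every ball of radius $r$ is within Gromov--Hausdorff distance $\eps r$ of an $r$-ball of $(\R^n,d_\al)$ (Section \ref{sec_metric}).
\item $d$ induces the usual topology, and $X$ has topological and Assouad--Nagata dimension $n$ (Section \ref{sec_metric}).
\item $X$ supports a $(1,1)$-Poincar\'e inequality (Section \ref{sec_pi}).
\item $X$ has analytic dimension $1$, with the coordinate $x$ as a global chart. Moreover, $\Leb^n$ has an Alberti representation by geodesic lines $\gamma$ such that $|(f\circ\gamma)'|=(\Lip f)\circ\gamma$ almost everywhere, for each Lipschitz function $f$ (Section \ref{sec_dim}).
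\item Up to scale, every pointed Gromov--Hausdorff limit of rescalings of $X$ is again $\R^n$ with a metric satisfying (2)--(5) (Section \ref{sec_concluded}).
\end{enumerate}
\end{theorem}

Say that $\D Y$ is \emph{$Q$-Loewner} if it is quasisymmetric to an Ahlfors $Q$-regular space with a $(1,Q)$-Poincar\'e inequality. The pinching in (1) cannot be improved, even if one asks only for this weaker property.

\begin{theorem}\label{thm_sharp}
For $n\ge3$, $Q>n$ and $\kappa\ge1$, the following are equivalent.
\begin{enumerate}
\item[(a)] $Q<1+(n-1)\kappa$.
\item[(b)] Some Hadamard manifold $Y^{n+1}$ with $-\kappa^2\le K\le-1$ and bounded $\nabla\Rm$ has $Q$-Loewner boundary.
\item[(c)] For some such $Y$, a visual metric on $\D Y$ is Ahlfors $Q$-regular, supports a $(1,1)$-Poincar\'e inequality, and has analytic dimension $1$.
\end{enumerate}
If the bound on $\nabla\Rm$ is dropped, (b) still implies $Q\le1+(n-1)\kappa$.
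\end{theorem}

The last sentence is essentially known. It combines Pansu's estimate for radial extensions \cite{Pa} with the vanishing of $\ell^p$-cohomology for Loewner boundaries \cite{BP2}. The new parts are existence in the whole open range and the exclusion of the endpoint.

The closest earlier construction on manifolds is that of Eriksson-Bique and Le Donne \cite{EL}. Using two H\"older vector fields, they obtain Ahlfors $Q$-regular PI metrics on $\R^n$ of analytic dimension $2$, for $n<Q\le1+n(n-1)/2$. For $n\geq 3$, our spaces are in particular examples of the kind requested in \cite[Question 1.3]{KS} and \cite[Questions 1.1, 1.2]{EM}. Our main concern, however, is the curvature.

Two features of \cite{KS} are not reproduced. We do not exhibit $X$ as a David--Semmes regular image of $(\R^n,d_\al)$; the relation between the two spaces is given by (2) instead. Also, $n=2$ has to be excluded, because a $Q$-Loewner $2$-sphere has $Q=2$ \cite[Theorem 1.2]{BK}.

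We leave two questions open.

\begin{question}
Can $Q=1+(n-1)\kappa>n$ occur when $\nabla\Rm$ is unbounded?
\end{question}

\begin{question}
Can a manifold as in Theorem \ref{thm_sharp}(c) cover a closed manifold?
\end{question}

\subsection*{Organization of the paper}
Section \ref{sec_overview} defines $X$ and $Y$ in terms of an admissible family of vector fields, and Section \ref{sec_construction} constructs such a family. Sections \ref{sec_metric}--\ref{sec_concluded} prove Theorem \ref{thm_main}. Section \ref{sec_sharp} proves Theorem \ref{thm_sharp}.

\section{Overview of the proof of Theorem \ref{thm_main}}\label{sec_overview}

\textbf{Standing assumptions.} Put $m=n-1$ and $b=\al^{-1}$. We first choose $\eta\in(0,b-1)$ small in terms of $n,b,\eps$, and then $M$ large. For $j\in\Z$ let
\[
t_j=j\log M,\qquad r_j=M^{-j},\qquad \ell_j=r_j^{\,b}.
\]
This notation is in force through Section \ref{sec_concluded}.

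\subsection*{Admissible families}
We regard $x$ as time, and a map $\R\times\R^m\to\R^m$ as a time-dependent vector field on $\R^m$. For a family $u^t(x,y)$ of such fields, indexed by $t\in\R$, set
\[
P=e^{-t}D_yu^t,\qquad W=e^{(b-1)t}\D_tu^t .
\]
If $|W|\le\eta$, then $u=\lim_{t\to\infty}u^t$ exists and
\begin{equation}\label{eq_tail}
|u-u^t|\le e^{-(b-1)t}.
\end{equation}

\begin{definition}
Let $2\le T\le M^{1/(4n+4)}$, and let $a_1,\dots,a_m\in\R^m$ be within $1/(2m)$ of the standard basis vectors. A family $u^t$, locally Lipschitz in $(t,x,y)$ and with $\dv_yu^t=0$, is \textbf{admissible} if the following hold for all $j\in\Z$.
\begin{description}
\item[(Ax1)] $|P|,|W|\le\eta$ almost everywhere. For $t\in[t_j+1,t_{j+1}]$ the field $u^t$ does not depend on $t$; we call it $u_j$.
\item[(Ax2)] $u-u_j=\dv_yB_j$ in the sense of distributions, where $B_j$ is an antisymmetric matrix field with $|B_j|\le\ell_{j+1}^2/r_{j+1}$.
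\item[(Ax3)] $\R$ is tiled by intervals $I=[x_0,x_0+Tr_j]$, called \emph{periods}, on each of which the flow $\Phi_x$ of $u_j$ started at time $x_0$ satisfies:
\begin{enumerate}
\item[(a)] $|y-y'|\le2|\Phi_x(y)-\Phi_x(y')|+T\ell_j$ for all $x\in I$ and all $y,y'$.
\item[(b)] For each $y$ and $i$ there is an interval $J\subset I$ of length $r_j$ with
\[
|\Phi_x(y+sa_i)-\Phi_x(y)|\le\ell_{j+1}\qquad(x\in J,\ |s|\le\ell_j).
\]
\end{enumerate}
\end{description}
\end{definition}

\subsection*{The definition of $X$ and $Y$}
Up to a constant factor, $Y$ is $\R\times\R^n$ with the Riemannian metric
\begin{equation}\label{eq_g}
g=dt^2+e^{2t}dx^2+e^{2bt}|dy-u^t\,dx|^2 .
\end{equation}
Let $d_t$ be the length metric on $\R^n$ given by the norms
\[
F_t(\dot x,\dot y)=\max\bigl(|\dot x|,\ e^{(b-1)t}|\dot y-u^t\dot x|\bigr),
\]
and define
\[
d=\sup_{t\in\R}\min(d_t,e^{-t}).
\]
If all $u^t$ vanish, then $d=d_\al$ and $g$ is a homogeneous metric with $-b^2\le K\le-1$.

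\subsection*{Discussion of the proof}
The curvature of $g$ sees only $P$, $W$ and their derivatives. These measure how \emph{fast} the fields stir $\R^m$ at each scale. The Poincar\'e inequality depends instead on what the stirring achieves over a \emph{long} time. A bounded number of slow shears, run for a time which is a small power of $M$, can contract a unit segment to length $M^{-b}$. This is (Ax3).

Consequently the oscillation of a function in $y$ at one scale is controlled by two terms. One is its derivative along the single continuous field
\[
V=\D_x+u\cdot\D_y .
\]
The other is a small multiple of its oscillation at the next scale. Axiom (Ax2) keeps the finer fields from interfering with this estimate. Iteration gives a Poincar\'e inequality with only $|Vf|$ on the right, which also forces the analytic dimension to be $1$.

The superposition of shears, each carried by the coarser flow with periodic resets, is modelled on the field of Armstrong and Vicol \cite{AV}, which was built to produce anomalous diffusion. The commutator estimate in Lemma \ref{lem_smooth} is of the kind introduced by DiPerna and Lions \cite{DL}.

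\subsection*{Notational conventions}
Through Section \ref{sec_concluded}, constants $C$ depend only on $n$ and $b$. Further dependence is shown by a subscript. The pointwise upper Lipschitz constant of $f$ is $\Lip f$.

\section{Construction of an admissible family}\label{sec_construction}

The metric $g$ has the orthonormal frame
\begin{equation}\label{eq_frame}
E_t=\D_t,\qquad E_x=e^{-t}(\D_x+u^t\cdot\D_y),\qquad E_i=e^{-bt}\D_{y_i}.
\end{equation}
Given $r=e^{-t_*}$, a time $x_*$ and a curve $\gamma:\R\to\R^m$, consider the coordinates
\begin{equation}\label{eq_change}
\bigl(t-t_*,\ (x-x_*)/r,\ (y-\gamma(x))/r^b\bigr)
\end{equation}
and the new family $r^{1-b}(u^t-\gamma')$. This change preserves $g$, the frame, $P$ and $W$. It multiplies $d$ by $r^{-1}$ and $\Leb^n$ by $r^{-Q}$. When $r$ is a power of $M$ and $\gamma'$ is locally Lipschitz, it preserves admissibility.

\begin{proposition}\label{prop_exist}
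For large $M$ there is a smooth admissible family such that $P$, $W$ and their derivatives of order at most $2$ along the frame \eqref{eq_frame} are bounded by $\eta$. The map $(x,y)\mapsto(Mx,M^by)$ multiplies $d$ by $M$.
\end{proposition}

Fix $\delta>0$, small in terms of $n,b,\eta$ and independent of $M$. We begin with a single scale.

\begin{lemma}\label{lem_stir}
For large $M$ there are $T$ and $a_i$ as in the definition of admissibility, and a smooth field $v$ on $[0,T]\times\R^m$ with flow $\psi_x$, such that:
\begin{enumerate}
\item $v=0$ for $x\in[0,1]\cup[T-1,T]$, and $\|v\|_{C^5}\le C\delta$.
\item $v=\dv_yB$ with $B$ antisymmetric and $|B|\le C\delta$.
\item For each $y$ and $i$ there is a unit time interval on which $|\psi_x(y+sa_i)-\psi_x(y)|\le\frac12M^{-b}$ for all $|s|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma_0:\R\to\R$ be smooth, $10$-periodic and of mean zero, with $\sigma_0'=1$ outside $[-\frac12,\frac12]+10\Z$. Put $\sigma_1=\sigma_0(\cdot+5)$. On any interval of length less than $4$, at least one of $\sigma_0,\sigma_1$ has derivative identically $1$.

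Let $N=M^{1/(5n+5)}$, and fix an integer $k>(5n+5)b$. Let $\theta\in(0,1/N)$ solve $1-N\theta=\theta^2$. For each $i$ pick an index $i'\ne i$, which is possible as $m\ge2$, and put $a_i=e_i+\theta e_{i'}$. For $c\in\{0,1\}$ consider the shears
\[
y\mapsto y-N\sigma_c(y_{i'})e_i,\qquad y\mapsto y-N\sigma_c(y_i)e_{i'} .
\]
A word in $\{0,1\}^k$ specifies a composition of $k$ shears, alternating between the two types and starting with the first.

Where $\sigma_c'=1$, the differential of the first type sends $e_i+\theta e_{i'}$ to $\theta(\theta e_i+e_{i'})$. That of the second sends $\theta e_i+e_{i'}$ to $\theta(e_i+\theta e_{i'})$. The segment $\{y+sa_i:|s|\le1\}$ has length less than $4$. So we can choose the letters one at a time in such a way that each shear maps the current segment affinely onto a segment $\theta$ times as long. For large $M$ we have $2\theta^k\le\frac12M^{-b}$.

Now go through all $i$ and all $2^k$ words. For each, perform the $k$ shears one after another, pause for unit time, and undo them. A shear is generated in time at most $N/\delta+2$ by a field such as $\beta(x)\sigma_c(y_{i'})e_i$, where $\|\beta\|_{C^5}\le C\delta$. Add a unit pause at each end. The total time $T$ is at most $CN/\delta$, which is less than $M^{1/(4n+4)}$ for large $M$. This gives (1) and (3).

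For (2), take $B_{ii'}=-B_{i'i}=\beta(x)\Sigma(y_{i'})$, where $\Sigma$ is a periodic primitive of $\sigma_c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_exist}]
\emph{Step 1: the recursion.}
Extend $v$ to be $T$-periodic in $x$, and put
\[
v_j(x,y)=(\ell_j/r_j)\,v(x/r_j,y/\ell_j).
\]
Suppose $u_{j-1}$ is given. On a period $[x_0,x_0+Tr_j]$ with $x_0\in Tr_j\Z$, let $\varphi_x$ be the flow of $u_{j-1}$ started at $x_0$, and define
\[
w_j(x,\cdot)=(\varphi_x)_*v_j(x,\cdot),\qquad u_j=u_{j-1}+w_j .
\]
These fields are smooth and divergence free. If $\psi^j_x$ is the flow of $v_j$ started at $x_0$, then the flow of $u_j$ on this period is
\begin{equation}\label{eq_flow}
\Phi_x=\varphi_x\circ\psi^j_x .
\end{equation}

Start the recursion from $u_{j_0}=0$. Since $v_{j_0}$ vanishes for $|x|\le r_{j_0}$, starting from $j_0-1$ instead changes nothing on $|x|\le r_{j_0}-T\sum_{j>j_0}r_j$. This set contains $|x|\le r_{j_0}/2$. So the fields stabilize on bounded time intervals as $j_0\to-\infty$, which defines $u_j$ for every $j\in\Z$.

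Fix a smooth $\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set
\[
u^t=u_{j-1}+\chi(t-t_j)w_j\qquad(t_j\le t\le t_{j+1}).
\]
The construction commutes with $(t,x,y)\mapsto(t-\log M,Mx,M^by)$. This gives the self-similarity.

\smallskip
\emph{Step 2: bounds for the flows.}
The formula for $w_j$ loses a derivative of $u_{j-1}$, but \eqref{eq_flow} does not. We therefore estimate flows. Let $\Phi^j_{x',x}$ be the flow of $u_j$ from time $x'$ to time $x$. We claim that, for a constant $A=A(n)$,
\begin{equation}\label{eq_ind}
\bigl|(r_j\D_x)^p(\ell_j\D_y)^q(D_y\Phi^j_{x',x}-\mathrm{Id})\bigr|\le A\delta
\qquad(|x-x'|\le r_j,\ p+|q|\le4).
\end{equation}
This is trivial for $j=j_0$. It also bounds $D_yu_j$, so all the flows above exist.

Assume \eqref{eq_ind} for $j-1$, and fix a point $(x',y')$. Use the coordinates \eqref{eq_change} with $r=r_j$, $x_*=x'$, and $\gamma$ the trajectory of $u_{j-1}$ through this point. In these coordinates put $\phi_x=\Phi^{j-1}_{0,x}$. Then $\phi_0=\mathrm{id}$ and $\phi_x(0)=0$.

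For $|x|\le T$, the derivatives of $D_y\phi_x$ of orders $1$ to $4$ are at most $A\delta/M$. Hence $\phi_x-\mathrm{id}$ and $D_y\phi_x-\mathrm{Id}$ are $O(T/M)$ in $C^4$, jointly in $(x,y)$, on $\{|x|\le T,\ |y|\le10\}$.

Let $|x|\le1$. If $0$ and $x$ lie in different periods, then $v_j$ vanishes between them and $\Phi^j_{0,x}=\phi_x$. Otherwise \eqref{eq_flow} gives
\[
\Phi^j_{0,x}=\phi_x\circ\phi_{x_0}^{-1}\circ\Psi_x\circ\phi_{x_0},
\]
where $\Psi_x$ is the flow from $0$ to $x$ of a translate of $v$. By Lemma \ref{lem_stir}(1), $\Psi_x-\mathrm{id}$ and $D_y\Psi_x-\mathrm{Id}$ have $C^4$ norm at most $C_0\delta$, with $C_0=C_0(n)$. By the chain rule, the left side of \eqref{eq_ind} at $y'$ is at most $C_0\delta+O(T/M)$. The claim follows with $A=2C_0$ when $M$ is large.

\smallskip
\emph{Step 3: the axioms.}
In the same coordinates,
\[
u_{j-1}=(\D_x\phi_x)\circ\phi_x^{-1},
\]
and $w_j$ is the pushforward of a translate of $v$ by $\phi_x\circ\phi_{x_0}^{-1}$. Both have $C^3$ norm at most $C\delta$ near the origin. So $P$, $W$ and their first two frame derivatives are at most $C\delta$ for $t\in[t_j,t_j+1]$. For $t\in[t_j+1,t_{j+1}]$ we have $W=0$, while $P$, $E_x$ and $E_i$ depend on $t$ only through the decreasing factors $e^{-t}$ and $e^{-bt}$. The bounds therefore persist. Taking $C\delta\le\eta$ proves the derivative bounds and (Ax1).

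Taking the divergence of a bivector field commutes with pushforward by volume preserving diffeomorphisms, since it is adjoint to the exterior derivative. On each period $\varphi_x$ is $2$-bilipschitz, by \eqref{eq_ind}. So Lemma \ref{lem_stir}(2) exhibits $w_j$ as the divergence of an antisymmetric matrix field of size at most $C\delta\ell_j^2/r_j$. Summing over the finer levels gives (Ax2).

Finally, $\psi^j_x$ moves points by at most $C\delta T\ell_j$. With \eqref{eq_flow} this gives (Ax3)(a), and Lemma \ref{lem_stir}(3) gives (Ax3)(b).
\end{proof}

\section{Metric structure and curvature}\label{sec_metric}

Except in Proposition \ref{prop_curv}, the family $u^t$ in Sections \ref{sec_metric}--\ref{sec_dim} is an arbitrary admissible one.

\begin{lemma}\label{lem_mono}
The metrics $d_t$ are nondecreasing in $t$. The function $d$ is a metric, and
\begin{equation}\label{eq_balls}
d(p,q)<e^{-t}\iff d_t(p,q)<e^{-t}.
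\end{equation}
The coordinate $x$ is $1$-Lipschitz for $d$, and every integral curve of $V$ is a geodesic parametrized by $x$.
\end{lemma}

\begin{proof}
The second entry $z$ in the definition of $F_t$ satisfies $\D_tz\ge(b-1)z-\eta|\dot x|$. This is nonnegative whenever $z\ge|\dot x|$, so $F_t$ is nondecreasing. Similarly $\D_tF_t\le CF_t$, so $d_t$ is continuous in $t$.

It follows that $d$ is finite and satisfies \eqref{eq_balls}. It is a metric because it is a supremum of metrics. For the last assertion, note that $F_t\ge|\dot x|$, and that $F_t(V)=1$ by \eqref{eq_tail}.
\end{proof}

By \emph{normal coordinates} at $(t_*,p)$ we mean \eqref{eq_change} with $x_*=x(p)$ and with $\gamma$ the trajectory of $u^{t_*}$ through $p$. In them $u^0(x,0)=0$, so (Ax1) gives
\begin{equation}\label{eq_normal}
|u^t(x,y)|\le\eta|y|+C\eta\qquad(t\ge-1).
\end{equation}

\begin{lemma}\label{lem_geom}
Parts (2) and (3) of Theorem \ref{thm_main} hold, and $d$ is complete.
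\end{lemma}

\begin{proof}
Use normal coordinates to turn a given ball into $B=B(0,1)$. By \eqref{eq_balls}, this is the unit ball of $d_0$. By \eqref{eq_normal}, it lies between the two boxes
\[
\{\max(|x|,|y|)<1\pm C\eta\}.
\]
Scaling back, we find that $\Leb^n(B(p,r))$ is comparable to $r^Q$, that $d$ induces the usual topology, and that closed balls are compact.

For two points of $B$, restricting the supremum defining $d$ to $t\in[-1,R]$ changes it by at most $e^{-R}$. The same is true for $d_\al$. For these $t$, paths from $B$ of $F_t$-length at most $e$ stay in a box of size $C$. On that box, $F_t$ is within a factor $1+C_R\eta$ of the norm for the zero family. Hence
\[
|d-d_\al|\le2e^{-R}+C_R\eta\quad\text{on }B\times B.
\]
Choosing $R$ large and then $\eta$ small proves (2).

The Assouad--Nagata dimension is at least the topological dimension $n$. For the upper bound, let $r=e^{-t}$ and give $\R^n$ the metric $\min(d_t/r,1)$. The flow of $u^t$ identifies each slab $\{kr\le x\le(k+1)r\}$ with $[0,1]\times\R^m$, carrying the Euclidean metric truncated at $1$. These identifications are uniformly bilipschitz. Distinct slabs of the same parity are at distance $1$.

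The Assouad--Nagata dimension of a union of two sets is the larger of their dimensions \cite[Theorem 2.7]{LS}. Apply this to the even and the odd slabs in the disjoint union of all these spaces, $t\in\R$, placed at mutual distance $1$. We obtain $c\in(0,1)$ with the following property. For every $t$, there is a cover of $\R^n$ by sets of $d_t$-diameter less than $r$, such that a set of $d_t$-diameter at most $cr$ meets at most $n+1$ of them. By \eqref{eq_balls} the members have $d$-diameter at most $r$. Since $d\le cr$ implies $d_t\le cr$, this proves (3).
\end{proof}

\begin{proposition}\label{prop_curv}
For the family of Proposition \ref{prop_exist}, part (1) of Theorem \ref{thm_main} holds.
\end{proposition}

\begin{proof}
In normal coordinates at any point, $g$ is uniformly comparable to the Euclidean metric on the unit box. So $g$ is complete. The nonzero brackets of the frame \eqref{eq_frame} are
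\[
[E_t,E_x]=-E_x+\sum_kW_kE_k,\quad [E_t,E_i]=-bE_i,\quad [E_i,E_x]=\sum_kP_{ki}E_k .
\]
By the Koszul formula, the components of $\Rm$ are universal polynomials in $b,P,W$ and the first frame derivatives of $P,W$. Those of $\nabla\Rm$ involve second derivatives as well. When $P=W=0$, the curvature operator is diagonal with entries among $-1,-b,-b^2$. Hence $\nabla\Rm$ is bounded and
\[
-b^2-C\eta\le K\le-1+C\eta .
\]
For small $\eta$, the manifold $Y=(\R^{n+1},(1-C\eta)g)$ has the stated curvature bounds.

The lines $t\mapsto(t,p)$ are geodesics. The length metric of $g$ on a level set of $t$ is within a factor $\sqrt2$ of $e^td_t$. By Lemma \ref{lem_mono}, these lines are all asymptotic to a single point $\omega$ as $t\to-\infty$. They fill $Y$, so they are all the geodesics issuing from $\omega$. Thus $\D Y\setminus\{\omega\}=\R^n$, and the level sets of $t$ are horospheres.

By \eqref{eq_balls}, the lines through $p$ and $q$ are at horospherical distance comparable to $1$ at the height $t=-\log d(p,q)$. In pinched negative curvature, this height is the Gromov product of $p$ and $q$ relative to $\omega$, up to a bounded error. So $d$ is a visual metric based at $\omega$; see \cite{Ha,BS}. Rescaling $g$ changes only the visual parameter.
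\end{proof}

\section{The Poincar\'e inequality}\label{sec_pi}

In this section $f$ is Lipschitz for $d$. We define $Vf$ to be the distribution $\D_xf+\dv_y(uf)$.

\subsection{The derivative along $V$}

\begin{lemma}\label{lem_alberti}
There is a measure $\Pi$ on the integral curves of $V$ such that $\Leb^n=\int\gamma_\#\Leb^1\,d\Pi(\gamma)$. The distribution $Vf$ is a function, and $|Vf|\le\Lip f$ almost everywhere.
\end{lemma}

\begin{proof}
For $t\ge0$, push $\Leb^m$ forward by the map that sends $y$ to the trajectory of $u^t$ through $(0,y)$. The marginal of this measure at each time is $\Leb^m$.

The field $u^0$ is Lipschitz in $y$, and $|u^t-u^0|\le2$. So the trajectories that meet a given compact set form a precompact family for locally uniform convergence. Let $\Pi$ be a subsequential limit of the measures as $t\to\infty$. It has the same marginals. Since $u^t\to u$ uniformly, it is carried by integral curves of $V$.

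By Lemma \ref{lem_mono}, $f\circ\gamma$ is Lipschitz and $|(f\circ\gamma)'|\le(\Lip f)\circ\gamma$. For a test function $\zeta$, integration by parts along the curves gives
\[
\Bigl|\int f\,V\zeta\Bigr|=\Bigl|\iint(f\circ\gamma)'\,(\zeta\circ\gamma)\,dx\,d\Pi\Bigr|\le\int|\zeta|\Lip f .\qedhere
\]
\end{proof}

\subsection{Passing from one scale to the next}
Define
\[
G_j(x,y)=\frac1{r_j}\fint_{|z|\le\ell_j}|f(x,y+z)-f(x,y)|\,dz .
\]
The two points involved are at distance at most $r_j$. So $G_j$ is bounded by the Lipschitz constant of $f$.

Let $\rho_s$ be a standard mollifier on $\R^m$ supported in the ball of radius $s$, and put $f_s=f*\rho_s$. Convolutions, gradients and divergences are taken in $y$ only. Write
\[
r=r_1,\qquad \ell=\ell_1,\qquad h=M^{1/2}\ell,\qquad\text{so that}\quad hr/\ell=\ell/h=M^{-1/2}.
\]
Let $\bar G(x,y)$ be the average of $G_1(x,\cdot)$ over the ball of radius $2h$ about $y$. Put $V_0=\D_x+u_0\cdot\D_y$.

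\begin{lemma}\label{lem_smooth}
The function $f_h$ is locally Lipschitz in the Euclidean sense, and:
\begin{enumerate}
\item $|f_h(x,y')-f_h(x,y)|\le Cr\,\bar G(x,y)$ if $|y-y'|\le\ell$.
\item $\int_A|f-f_h|\,dy\le CM^{-1/2}\int_{A'}G_1\,dy$ at each time, where $A'$ is the $h$-neighborhood of the measurable set $A\subset\R^m$.
\item $|V_0f_h|\le|Vf|*\rho_h+CM^{-1/2}\bar G$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
The definition of $G_1$ gives
\begin{equation}\label{eq_split}
|f-f_\ell|\le CrG_1,\qquad|\nabla f_\ell|\le C(r/\ell)G_1 .
\end{equation}
Split $f=f_\ell+(f-f_\ell)$. Then
\[
|\nabla f_h|\le|\nabla f_\ell|*\rho_h+|f-f_\ell|*|\nabla\rho_h|,
\]
which gives (1). The same splitting gives (2). With the Euclidean Poincar\'e inequality for $f_\ell$, it also shows that for each $(x,y)$ there is a constant $c$ with
\begin{equation}\label{eq_osc}
\fint_{|y'-y|\le h}|f(x,y')-c|\,dy'\le CM^{-1/2}\bar G(x,y).
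\end{equation}

Put $w=u-u_0$. As distributions,
\begin{align*}
V_0f_h={}&(Vf)*\rho_h+\bigl[u_0\cdot\nabla f_h-\dv(u_0f)*\rho_h\bigr]\\
&-\dv\bigl(w(f-f_\ell)\bigr)*\rho_h-\dv(wf_\ell)*\rho_h .
\end{align*}
Since $\dv u_0=0$, the bracket equals
\[
\int\bigl(u_0(x,y)-u_0(x,y')\bigr)\cdot\nabla\rho_h(y-y')\,\bigl(f(x,y')-c\bigr)\,dy' .
\]
By (Ax1), $|D_yu_0|\le e\eta$. So \eqref{eq_osc} bounds the bracket by $CM^{-1/2}\bar G$.

By \eqref{eq_tail}, $|w|\le\ell/r$. So \eqref{eq_split} bounds the third term by $C(\ell/h)\bar G$.

For the last term, (Ax2) gives $wf_\ell=\dv(B_0f_\ell)-B_0\nabla f_\ell$. The first summand is divergence free, because $B_0$ is antisymmetric. The second has size at most $C\ell G_1$. So the last term is also at most $C(\ell/h)\bar G$.

This proves (3). It also shows that all first derivatives of $f_h$ are locally bounded.
\end{proof}

\begin{lemma}\label{lem_step}
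If $M$ is large, then for every $j$ and every bounded open $E\subset X$,
\[
\int_EG_j\le C_M\int_{E'}|Vf|+\frac12\int_{E'}G_{j+1},
\]
where $E'$ is the $C_Mr_j$-neighborhood of $E$ in $X$.
\end{lemma}

\begin{proof}
By rescaling, assume $j=0$. Fix a period $I=[x_0,x_0+T]$, and let $\Phi_x$ be its flow, which preserves volume. Put
\[
\bar f(y)=f_h(x_0,y),\qquad H(y)=\int_I\bigl(|V_0f_h|+r\bar G\bigr)(x,\Phi_x(y))\,dx .
\]
For almost every $y$,
\begin{equation}\label{eq_transport}
|f_h(x,\Phi_x(y))-\bar f(y)|\le H(y)\qquad(x\in I).
\end{equation}
We set $H=\infty$ at the remaining points.

Let $|s|\le1$. Apply \eqref{eq_transport} to $y$ and $y+sa_i$, at times $x$ in the unit interval $J$ of (Ax3)(b). At these times Lemma \ref{lem_smooth}(1) compares the two values of $f_h$. Averaging over $J$ gives
\[
|\bar f(y+sa_i)-\bar f(y)|\le C\bigl(H(y)+H(y+sa_i)\bigr).
\]

Let $A$ be the open set of those $y$ whose trajectory meets $E$ during $I$, and let $A^*$ be its $CT$-neighborhood in $\R^m$. Any $z$ with $|z|\le2T$ is a sum of at most $CT$ vectors $sa_i$ with $|s|\le1$. Hence
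\begin{equation}\label{eq_chain}
\int_A|\bar f(y+z)-\bar f(y)|\,dy\le CT\int_{A^*}H .
\end{equation}

By (Ax3)(a), the unit ball about $\Phi_x(y)$ consists of points $\Phi_x(y+z)$ with $|z|\le2T$. Therefore
\[
G_0(x,\Phi_x(y))\le C\int_{|z|\le2T}\bigl|f(x,\Phi_x(y+z))-f(x,\Phi_x(y))\bigr|\,dz .
\]
Integrate this over $I\times A$. Replace $f$ by $f_h$, and use \eqref{eq_transport} and \eqref{eq_chain}. With $Z=\{(x,\Phi_x(y)):x\in I,\ y\in A^*\}$, we obtain
\[
\int_{E\cap(I\times\R^m)}G_0\le CT^{m+2}\int_Z\bigl(|V_0f_h|+r\bar G+|f-f_h|\bigr).
\]

Every point of $Z$ is joined to $E$ by two pieces of trajectories of $u_0$ and a segment in $\{x=x_0\}$. This path has $F_1$-length at most $CT$. So by \eqref{eq_balls}, $Z$ and its $2h$-neighborhood in the $y$ variables lie in $E'$. By Lemma \ref{lem_smooth}(2) and (3), the right side is at most
\[
CT^{m+2}\int_{E'\cap(I\times\R^m)}\bigl(|Vf|+M^{-1/2}G_1\bigr).
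\]
Here $T^{m+2}\le M^{1/4}$, and $C$ does not depend on $M$. Take $CM^{-1/4}\le\frac12$ and sum over the periods.
\end{proof}

\begin{theorem}\label{thm_pi}
For every ball $B\subset X$ of radius $R$,
\[
\fint_B|f-f_B|\le C_MR\fint_{C_MB}|Vf|,
\]
where $f_B$ is the mean of $f$ on $B$. In particular, part (4) of Theorem \ref{thm_main} holds.
\end{theorem}

\begin{proof}
By Ahlfors regularity we may assume that $R$ is a power of $M$. In normal coordinates, $B$ is then the unit ball, and it lies in the box $E=\{|x|,|y|<2\}$.

Iterate Lemma \ref{lem_step}. The radii $r_j$ are summable over $j\geq0$ and the $G_j$ are uniformly bounded, so
\[
\int_EG_0\le C_M\int_{C_MB}|Vf| .
\]
The function $f_1=f*\rho_1$ satisfies $|f-f_1|+|\nabla f_1|\le CG_0$. Also
\[
\D_xf_1=(Vf)*\rho_1-\dv(uf)*\rho_1 .
\]
Since $\dv u=0$, we may subtract $f(x,y)$ from $f$ when evaluating the last term at $(x,y)$. By \eqref{eq_normal}, that term is then at most $CG_0$ on $E$. The Euclidean Poincar\'e inequality for $f_1$ on the convex set $E$ now gives the assertion.

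By Lemma \ref{lem_alberti} we may replace $|Vf|$ by $\Lip f$. In a complete doubling space, the resulting inequality for Lipschitz functions is equivalent to the one with upper gradients \cite{Ke}.
\end{proof}

\section{The analytic dimension}\label{sec_dim}

\begin{theorem}\label{thm_dim}
Part (5) of Theorem \ref{thm_main} holds.
\end{theorem}

\begin{proof}
Let $f$ be Lipschitz. Almost every $p$ is a Lebesgue point of $Vf$ in the doubling space $X$. Fix such a point and put $c=Vf(p)$.

Since $Vx=1$, Theorem \ref{thm_pi} shows that $f-cx$ has mean oscillation $o(R)$ on $B(p,2R)$ as $R\to0$. This function is Lipschitz and the measure is doubling, so its oscillation on $B(p,R)$ is $o(R)$ as well. Thus
\[
f(q)-f(p)=Vf(p)\bigl(x(q)-x(p)\bigr)+o(d(p,q)).
\]
An integral curve of $V$ passes through $p$, so $\Lip x(p)=1$ by Lemma \ref{lem_mono}. Hence the coefficient is unique, $x$ is a chart, and $\Lip f(p)=|Vf(p)|$.

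The derivative of $f$ at $p$ along any integral curve of $V$ is $Vf(p)$. So the measure $\Pi$ of Lemma \ref{lem_alberti} is the required Alberti representation.
\end{proof}

\section{The proof of Theorem \ref{thm_main} concluded}\label{sec_concluded}

Take the family of Proposition \ref{prop_exist}. Only part (6) remains.

By self-similarity we may assume that the scale factors lie in $[1,M]$. After passing to a subsequence and rescaling the limit, we may assume that they equal $1$. Let $p_k$ be the base points. Normal coordinates at $(0,p_k)$ give admissible families with the same $T$ and $a_i$, each satisfying $u^0(x,0)=0$.

The bounds on $P$ and $W$ make these families locally bounded, uniformly in $k$. The bounds on the frame derivatives of $P$ and $W$ then make them uniformly locally Lipschitz in $(t,x,y)$. So a subsequence converges locally uniformly.

The limit is admissible. Indeed, (Ax1) passes to the limit directly. For (Ax2), use \eqref{eq_tail} and weak-$*$ limits of the $B_j$. For (Ax3), the flows converge, and so do the periods and the intervals $J$ along subsequences.

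The norms $F_t$ converge locally uniformly, and hence so do the metrics $d_t$. On a bounded set, $d$ is determined up to an error $e^{-R}$ by the $d_t$ with $|t|\le R$, once $R$ is large. So the metrics $d$ converge locally uniformly to the metric of the limit family. Their balls of a given radius about the origin lie in a fixed compact set.

The Gromov--Hausdorff limit is therefore the space of an admissible family. It satisfies (2)--(5) by Lemma \ref{lem_geom} and Theorems \ref{thm_pi} and \ref{thm_dim}. \qed

\section{Optimality of the pinching}\label{sec_sharp}

We now prove Theorem \ref{thm_sharp}. Clearly (c) implies (b).

\subsection{Existence}
Assume (a). Apply Theorem \ref{thm_main} with $\al^{-1}=(Q-1)/(n-1)\in(1,\kappa)$ and with $\al^{-2}+\eps\le\kappa^2$. The sphericalization of $X$ is $X\cup\{\omega\}$ with a metric comparable to
\[
\frac{d(p,q)}{(1+d(0,p))(1+d(0,q))}.
\]
This is a visual metric on $\D Y$ \cite{BS}.

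A complete $Q$-regular space with $Q>1$ and a $(1,1)$-Poincar\'e inequality is annularly quasiconvex \cite{Ko}. For such spaces, sphericalization preserves Ahlfors $Q$-regularity and the Poincar\'e inequality \cite{LiS}. It is locally bilipschitz away from $\omega$, so it also preserves the analytic dimension. This proves (c).

\subsection{Energy on large spheres}
Now let $Y^{n+1}$ be any Hadamard manifold with $-\kappa^2\le K\le-1$. Let $d$ be a metric on $\D Y$, quasisymmetric to a visual metric. Suppose it carries a $Q$-regular measure $\mu$ and supports a $(1,Q)$-Poincar\'e inequality with dilation constant $\Lambda$. From here on, constants may depend on all these data.

Identify $\D Y$ with the unit sphere $S$ of one tangent space. For $t\ge1$, let $g_t$ be the metric of the geodesic sphere of radius $t$, pulled back to $S$. Denote its balls by $B_t(\xi,R)$, its volume by $\vol_t=J_t\,d\xi$, and its shape operator by $U_t$. By comparison,
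\begin{equation}\label{eq_shape}
\D_tg_t=2g_t(U_t\cdot,\cdot),\qquad 1\le U_t\le\kappa+Ce^{-2t}.
\end{equation}

We use two standard facts. First, the spheres have bounded second fundamental form, so their balls of some fixed radius are uniformly bilipschitz to Euclidean balls. Second, put $\varrho_t(\xi)=\diam_dB_t(\xi,1)$. Then $\varrho_t\to0$ uniformly, and
\begin{equation}\label{eq_shadow}
B_d(\xi,c(R)\varrho_t(\xi))\subset B_t(\xi,R)\subset B_d(\xi,C(R)\varrho_t(\xi)),
\end{equation}
where $c(R)>0$, and $C(R)\to0$ as $R\to0$. For a visual metric this is the usual comparison of shadows with balls, and the statement is invariant under quasisymmetries. In particular, $\varrho_t$ takes comparable values at points a bounded $g_t$-distance apart.

\begin{lemma}\label{lem_energy}
Let $B$ be a $d$-ball, and let $f$ be $C^1$ on the open set $2\Lambda B\subset S$. Then
\[
\Bigl(\fint_B|f-f_B|\,d\mu\Bigr)^Q\le C\liminf_{t\to\infty}\int_{2\Lambda B}|df|_{g_t}^Q\,d\vol_t .
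\]
\end{lemma}

\begin{proof}
Take a maximal $1$-separated set $\{\xi_k\}$ for $g_t$. By \eqref{eq_shadow}, there is a partition of unity $\{\chi_k\}$ subordinate to the balls $B_t(\xi_k,2)$, with $\chi_k$ being $C/\varrho_t(\xi_k)$-Lipschitz for $d$. Let $c_k$ be the $\vol_t$-mean of $f$ on $B_t(\xi_k,1)$. For large $t$, the function $f^t=\sum c_k\chi_k$ is defined on $\Lambda B$, and it converges uniformly to $f$ there.

The local Poincar\'e inequality for $g_t$ controls the differences of neighboring $c_k$. Since $\mu(B_t(\xi_k,1))\le C\varrho_t(\xi_k)^Q$, this gives
\[
\int_{B_t(\xi_k,1)}(\Lip f^t)^Q\,d\mu\le C\int_{B_t(\xi_k,C)}|df|_{g_t}^Q\,d\vol_t .
\]
Sum over the balls meeting $\Lambda B$, using bounded overlap. Then apply the $(1,Q)$-Poincar\'e inequality to $f^t$ and let $t\to\infty$.
\end{proof}

Where $df\ne0$, let $\nu$ be the unit gradient of $f$ for $g_t$. By \eqref{eq_shape},
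\begin{equation}\label{eq_evol}
\D_t\log\bigl(|df|_{g_t}^QJ_t\bigr)=\tr U_t-Q\langle U_t\nu,\nu\rangle=1+(n-1)\kappa-Q-\Delta_t,
\end{equation}
where
\[
\Delta_t=(Q-1)\bigl(\langle U_t\nu,\nu\rangle-1\bigr)+\tr_{\nu^\perp}(\kappa-U_t).
\]
Let $U^\nu$ be the operator equal to $1$ on $\nu$ and to $\kappa$ on $\nu^\perp$. Both $U_t-1$ and $\kappa+Ce^{-2t}-U_t$ are bounded and positive semidefinite. Hence
\begin{equation}\label{eq_defect}
\Delta_t\ge c\,|U_t-U^\nu|^2-Ce^{-2t}.
\end{equation}

If $Q>1+(n-1)\kappa$, then by \eqref{eq_evol} the energy of every smooth $f$ on $S$ tends to $0$. For nonconstant $f$ this contradicts Lemma \ref{lem_energy}. The last sentence of Theorem \ref{thm_sharp} is proved.

\subsection{The endpoint}
It remains to rule out $Q=1+(n-1)\kappa$ when $\nabla\Rm$ is bounded. In this case $\kappa>1$, since $Q>n$.

\smallskip
\emph{Step 1: many rays have the extremal shape operator.}
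By \eqref{eq_evol} and \eqref{eq_defect}, the energy density $|df|_{g_t}^QJ_t$ of any function increases at most by a bounded factor over any time interval.

Fix a smooth nonconstant $f$. By Lemma \ref{lem_energy} and dominated convergence, its density has a positive limit on a set of positive Lebesgue measure. On that set $\int_1^\infty|U_t-U^\nu|^2dt<\infty$. By Egorov's theorem, the tails of this integral tend to $0$ uniformly on a subset $\Omega$ of positive measure.

The covariant $t$-derivative of $U_t$ is bounded by the Riccati equation, and that of $\nu$ is bounded by \eqref{eq_shape}. So $|U_t-U^\nu|\to0$ uniformly on $\Omega$. At points of $\Omega$, \eqref{eq_shape} thus reads
\[
\D_tg_t=2\kappa g_t-2(\kappa-1)\frac{df\otimes df}{|df|_{g_t}^2}+o(1),
\]
with errors measured in $g_t$. For fixed $s>0$ we integrate this equation from $t$ to $t+s$. With $\vartheta=df/|df|_{g_t}$, we get
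\begin{equation}\label{eq_model}
g_{t+s}=e^{2s}\vartheta^2+e^{2\kappa s}(g_t-\vartheta^2)+o(1)\qquad(t\to\infty),
\end{equation}
uniformly on $\Omega$.

\smallskip
\emph{Step 2: a ball almost filled by such rays.}
Differentiate the Riccati equation along the spheres. Since $U_t\ge1$, and $U_t$, $\Rm$ and $\nabla\Rm$ are bounded, the tangential covariant derivative of $U_t$ satisfies
\[
\D_t|\nabla U_t|^2\le-6|\nabla U_t|^2+C|\nabla U_t| .
\]
Hence $|\nabla U_t|\le C$. Now $\D_t\log J_t=\tr U_t$, and the norm of a fixed covector decays at least like $e^{-t}$. It follows that $|d\log J_t|_{g_t}\le C$.

So for each fixed $R$, the Lebesgue measure of $B_t(\xi,R)$ is comparable to $1/J_t(\xi)$. In particular, Lebesgue measure is doubling for a visual metric. Choose a density point $\xi_0$ of $\Omega$ for that metric. Then
\begin{equation}\label{eq_dense}
\vol_t\bigl(B_t(\xi_0,1)\setminus\Omega\bigr)\to0 .
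\end{equation}

Because $|\nabla U_t|\le C$, the eigenvalues of $U_t$ tend to $1,\kappa,\dots,\kappa$ uniformly on the whole of $B_t(\xi_0,1)$. For large $t$ the lowest eigenvalue is simple, with a definite gap. Its eigenlines form a line field $L_t$ with bounded covariant derivative. On $\Omega$, the angle between $L_t$ and $\nu$ tends to $0$.

\smallskip
\emph{Step 3: a function of small energy.}
The field $L_t$ has a flow box of uniform size at $\xi_0$. So there are a fixed $R_0\in(0,1)$ and smooth functions $\phi_t$ on $B_t(\xi_0,R_0)$ such that:
\begin{itemize}
\item $d\phi_t$ vanishes on $L_t$, and $|d\phi_t|_{g_t}\le C$;
\item $\phi_t$ grows at unit rate along a $g_t$-geodesic through $\xi_0$ orthogonal there to $L_t$.
\end{itemize}

By \eqref{eq_model}, on $\Omega\cap B_t(\xi_0,R_0)$ we have
\[
|d\phi_t|_{g_{t+s}}\le Ce^{-\kappa s}+o(1),\qquad J_{t+s}/J_t=e^{Qs}+o(1).
\]
Off $\Omega$ we use \eqref{eq_dense}. Since energy densities increase at most by a bounded factor, we conclude that
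\begin{equation}\label{eq_small}
\limsup_{\tau\to\infty}\int_{B_t(\xi_0,R_0)}|d\phi_t|_{g_\tau}^Q\,d\vol_\tau\le Ce^{-(\kappa-1)Qs}+o(1)\qquad(t\to\infty).
\end{equation}

Let $B$ be the $d$-ball about $\xi_0$ of radius $c(R_0)\varrho_t(\xi_0)/(2\Lambda)$. By \eqref{eq_shadow},
\[
B_t(\xi_0,R_1)\subset B\subset2\Lambda B\subset B_t(\xi_0,R_0)
\]
for a fixed $R_1>0$. So $B$ contains two $g_t$-balls of a fixed radius on which the values of $\phi_t$ differ by at least $R_1/2$. By \eqref{eq_shadow} and Ahlfors regularity, each of them has measure comparable to $\mu(B)$.

The mean oscillation of $\phi_t$ on $B$ is therefore bounded below, independently of $s$ and $t$. Taking $s$ large and then $t$ large, we see that \eqref{eq_small} contradicts Lemma \ref{lem_energy}. Thus (b) implies (a), and Theorem \ref{thm_sharp} is proved. \qed

\begin{thebibliography}{BP2}

\bibitem[AV]{AV} S. Armstrong and V. Vicol, \emph{Anomalous diffusion by fractal homogenization}, Ann. PDE 11 (2025).

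\bibitem[BK]{BK} M. Bonk and B. Kleiner, \emph{Quasisymmetric parametrizations of two-dimensional metric spheres}, Invent. Math. 150 (2002).

\bibitem[BP1]{BP1} M. Bourdon and H. Pajot, \emph{Poincar\'e inequalities and quasiconformal structure on the boundary of some hyperbolic buildings}, Proc. Amer. Math. Soc. 127 (1999).

\bibitem[BP2]{BP2} M. Bourdon and H. Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. 558 (2003).

\bibitem[BS]{BS} S. Buyalo and V. Schroeder, \emph{Elements of asymptotic geometry}, European Mathematical Society, 2007.

\bibitem[Ch]{Ch} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999).

\bibitem[DL]{DL} R. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem[EL]{EL} S. Eriksson-Bique and E. Le Donne, \emph{Non-smooth sub-Riemannian manifolds with non-integer dimension and a Poincar\'e inequality}, arXiv:2610.17863.

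\bibitem[EM]{EM} S. Eriksson-Bique and M. Murugan, \emph{Martingale and analytic dimensions}, arXiv:2609.38583.

\bibitem[Ha]{Ha} U. Hamenst\"adt, \emph{A new description of the Bowen--Margulis measure}, Ergodic Theory Dynam. Systems 9 (1989).

\bibitem[He]{He} E. Heintze, \emph{On homogeneous manifolds of negative curvature}, Math. Ann. 211 (1974).

\bibitem[HK]{HK} J. Heinonen and P. Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. 181 (1998).

\bibitem[Ke]{Ke} S. Keith, \emph{Modulus and the Poincar\'e inequality on metric measure spaces}, Math. Z. 245 (2003).

\bibitem[KS]{KS} B. Kleiner and A. Schioppa, \emph{PI spaces with analytic dimension 1 and arbitrary topological dimension}, arXiv:1504.06646.

\bibitem[Ko]{Ko} R. Korte, \emph{Geometric implications of the Poincar\'e inequality}, Results Math. 50 (2007).

\bibitem[LS]{LS} U. Lang and T. Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. (2005).

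\bibitem[LiS]{LiS} X. Li and N. Shanmugalingam, \emph{Preservation of bounded geometry under sphericalization and flattening}, Indiana Univ. Math. J. 64 (2015).

\bibitem[Pa]{Pa} P. Pansu, \emph{Cohomologie $L^p$ des vari\'et\'es \`a courbure n\'egative, cas du degr\'e 1}, Rend. Sem. Mat. Univ. Politec. Torino, special issue (1989).

\end{thebibliography}

\end{document}
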